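\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calF}{\mathcal F}
\newcommand{\calI}{\mathcal I}
\newcommand{\calO}{\mathcal O}
\newcommand{\calW}{\mathcal W}
\newcommand{\frakg}{\mathfrak g}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
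\DeclareMathOperator{\Tr}{Tr}

\title{\textbf{Dilatations of torsors, Stein varieties and Hilbert's tenth problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether a smooth quasi-projective variety is Stein. To a polynomial in $n$ variables we attach a holomorphically convex variety of dimension $n+3$ whose complete curves correspond bijectively to the integral zeros of the polynomial. It is a dilatation of a family of torsors under the universal vector extension of an elliptic curve. We also obtain the undecidability of holomorphic convexity and of the existence of a complete curve, and we show that the Stein property stays undecidable for quasi-affine varieties and for rational varieties.
\end{abstract}

\tableofcontents

\section{Introduction}

Our statements mix algebraic, analytic and algorithmic notions, so we first fix the language.

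\subsection{Notation and conventions}\label{conventions}

\begin{enumerate}
\item A variety is a separated, geometrically integral scheme of finite type over a subfield of $\bbC$. The complex space attached to a variety $X$ is denoted $X^{\an}$. We call $X$ Stein, or holomorphically convex, if $X^{\an}$ is so. A complete curve in $X$ is an integral proper curve in $X_{\bbC}$.
\item A complex space is holomorphically convex if and only if, on each sequence without accumulation point, some holomorphic function is unbounded. It is Stein if and only if it is holomorphically convex and its compact analytic subsets are finite, cf.\ \cite{GR79}. Holomorphic convexity passes to closed analytic subsets, and to preimages of Stein open sets under holomorphic maps.
\item The total space of a holomorphic vector bundle over a Stein manifold is Stein. The same holds for a principal $\bbC^*$-bundle, since the complement $N^\times$ of the zero section in a line bundle $N$ is closed in $N\oplus N^{-1}$.
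\item An open subset $W$ of a complex space $V$ is locally Stein at $v\in V$ if $W\cap\Omega$ is Stein for some open neighborhood $\Omega$ of $v$.
\item As an input of an algorithm, a variety is defined over $\bbQ$ and is given as a locally closed subscheme of a projective space, by equations and inequations.
\item If $P$ is a polynomial in $y=(y_1,\ldots,y_n)$, possibly vector-valued, we put
\[ Z(P)=\{y\in\bbZ^n\mid P(y)=0\}. \]
\end{enumerate}

\subsection{Motivation and goals}

Affine varieties are Stein. Serre discovered that the converse fails, cf.\ \cite[Ch.~VI, \S3]{Ha70}. Since then it has been a problem to recognize the Stein varieties from their algebraic structure. Hartshorne asked in \emph{loc.\ cit.} whether, for the complement of an irreducible curve of non-negative self-intersection in a projective surface, the absence of complete curves is enough. Ueda \cite{Ue83} showed that such complements depend on delicate invariants of the neighborhood of the curve. Neeman \cite{Ne88} related the quasi-affine case to Hilbert's fourteenth problem, and Brenner \cite{Br02} compared the Stein property with superheight conditions. For recent work on Stein complements of divisors, cf.\ \cite{HP24}.

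These works give necessary conditions, sufficient conditions and answers in special classes. The effective form of the general problem is the following.

\begin{flushleft}
\textsc{Question.} Is there an algorithm which decides whether a given smooth quasi-projective variety is Stein?
\end{flushleft}

We do not know a printed source for this formulation, nor an earlier result on it. We answer it negatively. In fact we show that no criterion whose hypotheses can be confirmed by a finite computation covers all Stein varieties, even among holomorphically convex varieties of one fixed diffeomorphism type.

Several problems of algebraic geometry are known to be undecidable by reduction from Hilbert's tenth problem \cite{Ma70}, cf.\ the survey \cite{Po14}. The closest to our work are Denef's theorems on polynomial rings and function fields \cite{De78}, and Poonen's theorem on automorphisms sending a point into a subvariety \cite{Po11}. From them we borrow the idea of representing integers by homomorphisms of algebraic groups and of reading these integers on Lie algebras. Those results ask for a morphism from a prescribed source. Here nothing is prescribed. When the equation has no solution, we have to exclude all compact subsets of positive dimension and to produce enough transcendental functions.

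Our tool is the dilatation, also called affine modification or, for group schemes, N\'eron blowup, cf.\ \cite[\S3.2]{BLR90}, \cite{KZ99} and \cite{MRR23}.

\subsection{A view on Serre's example motivating the construction}

Let $E$ be an elliptic curve and let $G$ be its universal vector extension, an extension of $E$ by $\bbG_a$. Serre's example is the surface $G$. It is not affine, but $G^{\an}\cong(\bbC^*)^2$ as complex Lie groups.

Let $C$ be a smooth projective curve. A class $\xi\in H^1(C,\calO_C)$ defines a $\bbG_a$-torsor over $C$, hence a $G$-torsor $T_\xi$. The torsor $T_\xi$ depends algebraically on $\xi$. It has a section exactly when $\xi$ comes from a morphism $C\to E$, and this is a discrete condition. So a lattice appears in an algebraic family.

Analytically, $T_\xi$ is a torus bundle given by two line bundles of degree zero. Now replace one fiber of $T_\xi\to C$ by the tangent space of this fiber at one point. This operation is a dilatation. We will see that the result is a closed submanifold of an affine bundle of negative degree, and that it is therefore holomorphically convex. It contains a compact curve if and only if $T_\xi$ has a section. If we also prescribe the tangent vector of the section at the chosen point, we can impose a polynomial equation on the lattice point.

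The embedding into an affine bundle uses the characters of $G^{\an}$. It exists only in the analytic category.

\subsection{Results}

The numbers in parentheses indicate where each assertion is proved.

\begin{thm}\label{thmA}
Let $n\geqslant1$. To each $P\in\bbQ[y_1,\ldots,y_n]$ one can attach, by an algorithm, a smooth quasi-projective variety $X_P$ over $\bbQ$ of dimension $n+3$, together with a smooth morphism $X_P\to\bbA^n$, with the following properties.
\begin{enumerate}
\item The variety $X_P$ is holomorphically convex.\quad(\ref{main})
\item There is exactly one complete curve in $X_P$ above each point of $Z(P)$. These curves are the only irreducible compact analytic subsets of positive dimension in $X_P^{\an}$.\quad(\ref{main})
\item The variety $X_P$ is Stein if and only if $P$ has no zero in $\bbZ^n$.\quad(\ref{main})
\item The diffeomorphism type of $X_P^{\an}$ does not depend on $P$.\quad(\ref{diffeo})
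\end{enumerate}
\end{thm}

\begin{thm}\label{thmB}
Let $d\geqslant14$. No algorithm decides whether a smooth quasi-projective variety of dimension $d$ is Stein, and no algorithm decides whether it contains a complete curve. The set of smooth quasi-projective Stein varieties of dimension $d$ over $\bbQ$ is not recursively enumerable.\quad(\ref{undecidable})
\end{thm}

The construction has the following further consequences.

\begin{prop}\label{propC}\leavevmode
\begin{enumerate}
\item Every recursively enumerable subset of $\bbZ$ is the set of $a\in\bbC$ with non-Stein fiber, for some smooth morphism from a quasi-projective variety to $\bbA^1$.\quad(\ref{resets})
\item Holomorphic convexity is undecidable for smooth quasi-projective varieties of any fixed dimension $d\geqslant15$.\quad(\ref{convexity})
\item The Stein property is undecidable for smooth quasi-affine varieties of any fixed dimension $d\geqslant15$.\quad(\ref{quasiaffinecor})
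\item The set of points at which a Zariski open subset of an affine variety is not locally Stein need not be constructible, and no algorithm decides whether it is empty.\quad(\ref{quasiaffinecor})
\item The Stein property is undecidable for smooth quasi-projective rational varieties of any fixed dimension $d\geqslant50$.\quad(\ref{rational})
\end{enumerate}
\end{prop}

\begin{rmk}
We prove no undecidability in dimension at most $13$. Theorem \ref{thmA} does show that an algorithm in dimension $5$ would solve Hilbert's tenth problem in two unknowns. We also do not settle the algebraic analogues of the Question, namely whether one can decide that a variety is affine or that it has a non-constant regular function. The varieties $X_P$ are never affine, because they contain $G$ as a closed subvariety.
\end{rmk}

\subsection{Structure of the paper}

Section \ref{secdil} recalls dilatations along a section and their analytic counterparts. Section \ref{sectorus} is purely analytic and treats dilatations of torus bundles over a compact curve. Section \ref{sectorsors} constructs the algebraic families and proves Theorem \ref{thmA}. Section \ref{secundec} derives the undecidability statements. Section \ref{secspecial} is devoted to quasi-affine and rational varieties.

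\section{Dilatations along a section}\label{secdil}

\subsection{Definition}

Let $S$ be a smooth variety and let $T\to S$ be a smooth separated morphism of relative dimension $r$. Let $\Delta\subset S$ be an effective Cartier divisor, not necessarily reduced, and let $e:\Delta\to T$ be an $S$-morphism. Let $\calI\subset\calO_T$ be the ideal of the closed subscheme $e(\Delta)$. The letter $\zeta$ always denotes a local equation of $\Delta$.

\begin{dfn}[cf.\ \cite{MRR23}]
The dilatation $\Bl_e^\Delta T$ is the scheme, affine over $T$, which is locally the relative spectrum of the subalgebra $\calO_T[\calI/\zeta]$ of $\calO_T[1/\zeta]$.
\end{dfn}

\begin{fact}\label{localform}
The dilatation has the following properties.
\begin{enumerate}
\item Above $T\setminus e(\Delta)$ it is the open subscheme where $\zeta\neq0$. In particular $\Bl_e^\Delta T\to T$ is an isomorphism over $S\setminus\Delta$.
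\item Near a point of $e(\Delta)$, choose $g_1,\ldots,g_r\in\calI$ whose differentials form a basis of $\Omega_{T/S}$. After shrinking $T$,
\begin{equation}\label{eqlocal}
\Bl_e^\Delta T=\{(t,u)\in T\times\bbA^r\mid g_j(t)=\zeta u_j\text{ for all }j\}.
\end{equation}
\item It is smooth over $S$.
\item Let $V\to T$ be a morphism such that $\zeta$ is a non-zero-divisor on $V$. It lifts to $\Bl_e^\Delta T$ if and only if $\calI\calO_V\subset\zeta\calO_V$, and the lift is unique. In particular, a section of $T\to S$ lifts if and only if it extends $e$.
\end{enumerate}
\end{fact}

\begin{proof}
Assertions (1) and (4) are immediate from the definition. For (2), shrink $T$ so that $g:T\to\bbA^r_S$ is \'etale and $\calI=(\zeta,g_1,\ldots,g_r)$. Let $T'$ be the right-hand side of \eqref{eqlocal}. The morphism $u:T'\to\bbA^r_S$ is the base change of $g$ by multiplication by $\zeta$, so it is \'etale. Thus $T'$ is smooth over $S$, and $\zeta$ is a non-zero-divisor on $T'$. The surjection $\calO_{T'}\to\calO_T[\calI/\zeta]$ becomes bijective when $\zeta$ is inverted, so it is bijective. This proves (2) and (3).
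\end{proof}

\subsection{The analytic setting}\label{analyticdil}

Now let $T\to S$ be a holomorphic submersion of complex manifolds, with a holomorphic section $e$ over an effective divisor $\Delta$. The local models of Fact \ref{localform}(1) and (2) still make sense, and they visibly have the universal property (4). So they glue to a complex manifold, again denoted $\Bl_e^\Delta T$. Since the local models are the same, the analytification of an algebraic dilatation is the analytic dilatation of the analytified data.

\section{Dilatations of torus bundles over a compact curve}\label{sectorus}

In this section $C$ is a compact connected Riemann surface of genus $\gamma$, $Y$ is a Stein manifold and $p:C\times Y\to Y$ is the projection. A subscript $y$ means restriction to $C\times\{y\}$.

\subsection{Affine bundles of negative degree}

The next lemma is a relative version of a classical fact on divisors with ample normal bundle. Its proof is the usual stabilization argument, cf.\ \cite[Ch.~III, \S4]{Ha70}.

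\begin{lem}\label{affinebundle}
Let $M_1,\ldots,M_s$ be holomorphic line bundles on $C\times Y$ having negative degree on each fiber of $p$. Let $A\to C\times Y$ be a holomorphic affine bundle modelled on $M_1\oplus\cdots\oplus M_s$. Then $A$ is holomorphically convex.
\end{lem}

\begin{proof}
Put $\calW=\bigoplus_jM_j^{-1}$. Let $\calF_k$ be the locally free sheaf on $C\times Y$ of holomorphic functions on $A$ which are polynomials of degree at most $k$ on the fibers. Taking leading forms gives exact sequences
\begin{equation}\label{eqfiltration}
0\longrightarrow\calF_{k-1}\longrightarrow\calF_k\longrightarrow\Sym^k\calW\longrightarrow0.
\end{equation}
Assume that $k>2\gamma$. On each fiber of $p$, the bundle $\Sym^k\calW$ is a sum of line bundles of degree at least $k$. So it is globally generated there, and its $H^1$ vanishes. By Grauert's coherence and base change theorems \cite[Ch.~III]{BS76}, all direct images below are coherent, $R^1p_*\Sym^k\calW=0$, and
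\begin{equation}\label{eqgenerated}
p^*p_*\Sym^k\calW\longrightarrow\Sym^k\calW\quad\text{is surjective.}
\end{equation}

Let $(a_\nu)$ be a sequence in $A$ without accumulation point, and let $(x_\nu,y_\nu)$ be its image in $C\times Y$. If $(y_\nu)$ has no accumulation point, a holomorphic function on $Y$ is unbounded on it. So we may pass to a subsequence and assume that $(x_\nu,y_\nu)$ converges to a point $(x,y)$. In a trivialization near $(x,y)$, write $a_\nu=(x_\nu,y_\nu,u_\nu)$. Then $|u_\nu|\to\infty$, and we may assume that $u_\nu/|u_\nu|$ converges to a vector $u\neq0$.

By \eqref{eqfiltration}, the maps $R^1p_*\calF_{k-1}\to R^1p_*\calF_k$ are surjective for $k>2\gamma$. Their stalks at $y$ are finitely generated modules over the noetherian ring $\calO_{Y,y}$. Hence these maps are bijective at $y$ for large $k$. Fix such a $k$. The long exact sequence shows that $p_*\calF_k\to p_*\Sym^k\calW$ is surjective on stalks at $y$.

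By Cartan's Theorem A, the sheaf $p_*\calF_k$ is generated by its global sections. Together with \eqref{eqgenerated}, this provides $f\in H^0(C\times Y,\calF_k)$ whose leading form at $(x,y)$ does not vanish at $u$. Then $f(a_\nu)/|u_\nu|^k$ has a non-zero limit, so $f$ is unbounded on the sequence.
\end{proof}

\subsection{Holomorphic convexity}\label{torussetup}

Let $N_1,\ldots,N_r$ be holomorphic line bundles on $C\times Y$ having degree zero on each fiber of $p$. Let $T\to C\times Y$ be the fiber product of $N_1^\times,\ldots,N_r^\times$. Let $D$ be a non-zero effective divisor on $C$, put $\Delta=D\times Y$, and let $e$ be a holomorphic section of $T$ over $\Delta$. We put
\[ X=\Bl_e^\Delta T. \]

Near a point of $\Delta$, extend $e$ to a section of $T$ and use it to trivialize the bundles $N_j$. We get fiber coordinates $t_j\in\bbC^*$ in which $e$ is given by $t_j=1$. By \eqref{eqlocal}, the dilatation is locally
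\begin{equation}\label{eqtorus}
X=\{(x,y,u)\mid 1+\zeta u_j\neq0\text{ for all }j\},\qquad t_j=1+\zeta u_j.
\end{equation}

\begin{prop}\label{convex}
The manifold $X$ is a closed submanifold of an affine bundle as in Lemma \ref{affinebundle}. In particular $X$ is holomorphically convex.
\end{prop}

\begin{proof}
Put $N=\bigoplus_j(N_j\oplus N_j^{-1})$ and embed $T$ in $N$ by $t\mapsto(t_j,t_j^{-1})_j$. This is a closed embedding. Let $A=\Bl_e^\Delta N$.

If $\tilde e$ is a local section of $N$ extending $e$, then $A$ has fiber coordinates $u$ in which $A\to N$ reads $u\mapsto\tilde e+\zeta u$. Another choice of $\tilde e$ differs by a multiple of $\zeta$, so it changes $u$ by a translation. Hence $A$ is an affine bundle modelled on $N(-\Delta)$. The summands of $N(-\Delta)$ have degree $-\deg D<0$ on each fiber of $p$.

The universal property gives a map $X\to A$. It is a closed embedding over the complement of $\Delta$. Near $\Delta$, let $u_j,u_j'$ be the coordinates on $A$ attached to $N_j,N_j^{-1}$ and to the trivialization used in \eqref{eqtorus}. Our map is then given by $u_j'=-u_j/(1+\zeta u_j)$. Consider the closed subspace of $A$ defined by
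\[ u_j+u_j'+\zeta u_ju_j'=0\qquad(1\leqslant j\leqslant r). \]
On it we have $(1+\zeta u_j)(1+\zeta u_j')=1$. So $1+\zeta u_j$ is invertible there, and $X$ maps isomorphically onto this subspace.
\end{proof}

\subsection{Compact analytic subsets}

The data are still those of \S\ref{torussetup}. Let $\Sigma\subset Y$ be the set of points $y$ such that $T_y\to C$ has a holomorphic section whose restriction to $D$ is $e_y$. Such a section is unique. Indeed, the ratio of two of them is a holomorphic map $C\to(\bbC^*)^r$, so it is constant, and it equals $1$ on $D$. By \eqref{eqtorus}, the section lifts to $X_y$. We denote the image of the lift by $C_y\subset X$.

\begin{prop}\label{compact}
The irreducible compact analytic subsets of positive dimension in $X$ are the curves $C_y$ for $y\in\Sigma$.
\end{prop}

\begin{proof}
Let $K$ be such a subset. Since $Y$ is Stein, $K$ lies in one fiber $X_y$. By Proposition \ref{convex}, the fibers of $X_y\to C$ are Stein. So $K$ is a curve, finite over $C$. Let $\widetilde K$ be its normalization, and let $\nu:\widetilde K\to C$ be the induced map, of degree $d$.

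The map $\widetilde K\to T_y$ consists of nowhere vanishing sections $\sigma_j$ of $\nu^*N_{j,y}$. Put
\[ s_j=\tfrac1d\Tr_\nu(\sigma_j)\in H^0(C,N_{j,y}). \]
Near $\nu^{-1}(D)$, formula \eqref{eqtorus} gives $\sigma_j=1+(\nu^*\zeta)u_j$ with $u_j$ holomorphic. Therefore, near $D$,
\[ s_j=1+\zeta\cdot\tfrac1d\Tr_\nu(u_j). \]
In particular $s_j\neq0$. As $N_{j,y}$ has degree zero, $s_j$ vanishes nowhere. Thus $s=(s_j)$ is a section of $T_y$ which extends $e_y$, and $y\in\Sigma$.

The function $\sigma_j/\nu^*s_j$ is holomorphic on $\widetilde K$ and equals $1$ above $D$. So it is identically $1$. Hence $K$ and $C_y$ agree over $C\setminus D$, and $K=C_y$.
\end{proof}

\begin{cor}\label{criterion}
Let $Y'$ be a closed analytic subset of a Stein open subset of $Y$. The preimage of $Y'$ in $X$ is Stein if and only if $Y'\cap\Sigma=\varnothing$.
\end{cor}

\begin{proof}
Combine Propositions \ref{convex} and \ref{compact} with \S\ref{conventions}(2).
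\end{proof}

\section{Families of torsors under the universal vector extension}\label{sectorsors}

\subsection{The group and the curve}\label{data}

Fix an elliptic curve $E$ over $\bbQ$ without complex multiplication, for instance one with non-integral $j$-invariant. Write $E^{\an}=\bbC/\Lambda$. Thus
\begin{equation}\label{eqnocm}
\{a\in\bbC\mid a\Lambda\subset\Lambda\}=\bbZ.
\end{equation}
We have $\mathrm{Ext}(E,\bbG_a)=H^1(E,\calO_E)$ by \cite[Ch.~VII]{Se59}. So a non-zero class $\theta\in H^1(E,\calO_E)$ defines an extension of commutative algebraic groups over $\bbQ$
\[ 0\longrightarrow\bbG_a\longrightarrow G\longrightarrow E\longrightarrow0, \]
whose class as a $\bbG_a$-torsor is $\theta$. We write $G$ additively and view $\bbG_a$ as a subgroup of $G$.

\begin{fact}[Serre]\label{serre}
The complex Lie group $G^{\an}$ is isomorphic to $(\bbC^*)^2$.
\end{fact}

\begin{proof}
The kernel of the exponential map $\bbC^2\to G^{\an}$ projects isomorphically onto $\Lambda$. If it were contained in a complex line, this line would give a holomorphic section of $G\to E$, contradicting $\theta\neq0$. So the kernel is generated by a basis of $\bbC^2$.
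\end{proof}

If $f$ is a morphism from a curve to $E^m$, we regard $df$ as a holomorphic $1$-form with values in $\bbC^m$.

\begin{dfn}\label{admissible}
An admissible curve of type $(m,n)$ consists of a smooth projective geometrically connected curve $C$, a rational point $c$, and morphisms $f_1,\ldots,f_n:C\to E^m$ sending $c$ to $0$, all defined over $\bbQ$, subject to the following condition. If $g:C_\bbC\to E_\bbC^m$ is a morphism and $dg=\sum_ia_i\,df_i$ with $a\in\bbC^n$, then $a\in\bbZ^n$.
\end{dfn}

\begin{ex}\label{exone}
There is an admissible curve of type $(1,n)$ for every $n\geqslant1$. Indeed, by Bertini's theorem we can cut $E^n$ by $n-1$ successive smooth ample hypersurface sections, defined over $\bbQ$ and passing through $c=0$. Let $C$ be the resulting curve and let $f_i$ be the projections. By Lefschetz's hyperplane theorem, $C$ is geometrically connected and $H_1(C^{\an},\bbZ)\to\Lambda^n$ is surjective.

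Assume that $dg=\sum_ia_i\,df_i$, and let $\lambda\in\Lambda$. Integrate along a cycle whose image in $\Lambda^n$ has entry $\lambda$ in position $i$ and $0$ elsewhere. We get $a_i\lambda\in\Lambda$. So $a_i\in\bbZ$ by \eqref{eqnocm}.
\end{ex}

\begin{ex}\label{extwo}
Take $C=E$ and $c=0$, and let $f_i:E\to E^n$ be the inclusion of the $i$-th factor. By \eqref{eqnocm}, this is an admissible curve of type $(n,n)$.
\end{ex}

\subsection{The torsors and their sections}\label{torsors}

Fix an admissible curve of type $(m,n)$. Put $C_0=C\setminus\{c\}$, and let $C_1$ be an affine open neighborhood of $c$. Since $C_0$ and $C_1$ are affine, each $f_i$ has lifts
\[ s_{i,0}:C_0\to G^m,\qquad s_{i,1}:C_1\to G^m. \]
We normalize them so that $s_{i,1}(c)=0$. On $C_0\cap C_1$, the difference $\phi_i=s_{i,1}-s_{i,0}$ takes its values in $\bbG_a^m$.

\begin{dfn}
Let $T\to C\times\bbA^n$ be the $G^m$-torsor obtained by gluing the charts $G^m\times C_0\times\bbA^n$ and $G^m\times C_1\times\bbA^n$ according to the rule
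\begin{equation}\label{eqglue}
g_1=g_0+\sum_{i=1}^ny_i\,\phi_i(x).
\end{equation}
Here $x\in C_0\cap C_1$, $y\in\bbA^n$, and $g_0,g_1$ are the coordinates in $G^m$ on the two charts.
\end{dfn}

For $y\in\bbZ^n$, the pair $s_y=(\sum_iy_is_{i,0},\sum_iy_is_{i,1})$ satisfies \eqref{eqglue}. So it is a section of $T_y\to C$.

\begin{lem}\label{sections}
Let $y\in\bbC^n$. Then $T_y\to C$ has a holomorphic section if and only if $y\in\bbZ^n$. In this case its holomorphic sections are the translates of $s_y$ by the elements of $G^m(\bbC)$.
\end{lem}

\begin{proof}
Let $\Theta\in H^1(E^m,\calO)^{\oplus m}$ be the class of the torsor $G^m\to E^m$. The difference of two lifts of a map $g:C\to E^m$, over $C_1$ and over $C_0$, is a \v Cech cocycle representing $g^*\Theta$. In particular $\phi_i$ represents $f_i^*\Theta$.

Let $(g_0,g_1)$ be a holomorphic section of $T_y$. By \eqref{eqglue}, the maps $g_0$ and $g_1$ lift one and the same holomorphic map $g:C\to E^m$, and
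\[ g^*\Theta=\sum_iy_i\,f_i^*\Theta. \]
The Hodge isomorphism $H^1(\calO)\cong\overline{H^0(\Omega^1)}$ commutes with pullbacks. It sends $\theta$ to a non-zero multiple of the conjugate of the invariant differential of $E$. So the last equality reads $\overline{dg}=\sum_iy_i\,\overline{df_i}$. By Definition \ref{admissible}, we get $\bar y\in\bbZ^n$, that is, $y\in\bbZ^n$.

Two sections differ by a holomorphic map $C\to G^m$, which is constant by Fact \ref{serre}.
\end{proof}

\subsection{The varieties $X_P$}\label{varieties}

We keep the data of \S\ref{torsors}. Let $z$ be a local parameter of $C$ at $c$. Put
\[ D=2c=\Spec\bbQ[z]/(z^2),\qquad\Delta=D\times\bbA^n,\qquad\frakg=\Lie(G^m). \]
A morphism $\Delta\to G^m$ which vanishes on $\{c\}\times\bbA^n$ is the same thing as an element $w\in\frakg\otimes\bbQ[y]$. We denote this morphism by $zw$. Let $\tau_i\in\frakg$ be the vector such that $s_{i,1}|_D=z\tau_i$.

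\begin{dfn}\label{defXP}
Let $P\in\frakg\otimes\bbQ[y]$. Let $e_P$ be the section of $T$ over $\Delta$ given, in the chart above $C_1$, by
\[ g_1=z\Big(\sum_{i=1}^ny_i\tau_i+P(y)\Big). \]
We put $X_P=\Bl_{e_P}^\Delta T$.
\end{dfn}

\begin{fact}\label{quasiproj}
The scheme $X_P$ is a quasi-projective variety of dimension $n+2m+1$, smooth over $C\times\bbA^n$. It can be computed from $P$.
\end{fact}

\begin{proof}
The morphisms $X_P\to T\to E^m\times C\times\bbA^n$ are affine and of finite type, so $X_P$ is quasi-projective. Smoothness is Fact \ref{localform}(3). It implies that the open subset $G^m\times C_0\times\bbA^n$ is dense, so $X_P$ is geometrically integral of the stated dimension.

The data of \S\ref{data} and \S\ref{torsors} do not depend on $P$. From them and from $P$, formulas \eqref{eqlocal} and \eqref{eqglue} give affine charts of $X_P$ and their transition maps. An immersion into a projective space exists. One is found by enumerating candidates and testing them by elimination.
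\end{proof}

\begin{thm}\label{main}
The variety $X_P$ is holomorphically convex. Its irreducible compact analytic subsets of positive dimension are complete curves $C_y$, one above each $y\in Z(P)$, and each of them maps isomorphically onto $C$.

If $Y'$ is a closed analytic subset of a Stein open subset of $\bbC^n$, then the preimage of $Y'$ in $X_P^{\an}$ is Stein if and only if $Y'\cap Z(P)=\varnothing$. In particular $X_P$ is Stein if and only if $Z(P)=\varnothing$.
\end{thm}

\begin{proof}
By Fact \ref{serre}, there is an isomorphism of complex Lie groups
\[ (\chi_1,\ldots,\chi_{2m}):(G^m)^{\an}\longrightarrow(\bbC^*)^{2m}. \]
The restriction of $\chi_j$ to $\bbG_a^m(\bbC)=\bbC^m$ is $\exp\circ\,\ell_j$ for a linear form $\ell_j$. So $T^{\an}$ is the fiber product of $N_1^\times,\ldots,N_{2m}^\times$, where $N_j$ is the holomorphic line bundle on $C^{\an}\times\bbC^n$ with transition function
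\[ \exp\Big(\sum_iy_i\,\ell_j(\phi_i(x))\Big). \]
This function has a logarithm, so $N_j$ has degree zero on each $C\times\{y\}$. By \S\ref{analyticdil}, the manifold $X_P^{\an}$ is therefore of the type studied in \S\ref{torussetup}, with $Y=\bbC^n$.

In view of Propositions \ref{convex} and \ref{compact} and Corollary \ref{criterion}, it remains to show that $\Sigma=Z(P)$. By Lemma \ref{sections}, we have $\Sigma\subset\bbZ^n$. For $y\in\bbZ^n$, the same lemma shows that $s_y$ is the only section of $T_y$ which agrees with $e_P$ at the point $c$. Its restriction to $D$ is $z\sum_iy_i\tau_i$. So it agrees with $e_P$ on $D$ if and only if $P(y)=0$.
\end{proof}

\begin{fact}\label{diffeo}
The manifolds $X_P^{\an}$ and $X_0^{\an}$ are diffeomorphic.
\end{fact}

\begin{proof}
Let $\rho$ be a smooth complex-valued function on $C^{\an}$ which equals $z$ near $c$. Translation by $\exp(\rho(x)P(y))\in G^m(\bbC)$ is a diffeomorphism of $T^{\an}$ over $C^{\an}\times\bbC^n$. It is biholomorphic above a neighborhood of $\Delta$, and it sends $e_0$ to $e_P$. So it lifts to the dilatations.
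\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Use the admissible curve of Example \ref{exone}, so that $m=1$. Fix a non-zero vector $v\in\frakg$. For a scalar polynomial $P$, put $X_P=X_{Pv}$. Then apply Fact \ref{quasiproj}, Theorem \ref{main} and Fact \ref{diffeo}.
\end{proof}

\begin{ex}
Take $n=1$, $C=E$ and $P=0$. We get a smooth algebraic family of threefolds over $\bbA^1$ whose fiber at $y\in\bbC$ is Stein if and only if $y\notin\bbZ$. The total space is a holomorphically convex fourfold. Its Remmert reduction contracts infinitely many disjoint elliptic curves and nothing else.
\end{ex}

\section{Undecidability}\label{secundec}

In this section and in \S\ref{secquasiaffine}, $P$ is a scalar polynomial and $X_P$ is the variety of Theorem \ref{thmA}. We use the following two forms of the negative solution of Hilbert's tenth problem.

\begin{thm}[Davis--Putnam--Robinson--Matiyasevich \cite{Ma70}, \cite{Da73}]\label{dprm}
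For every recursively enumerable set $R\subset\bbZ$, there are $n\geqslant1$ and $P\in\bbZ[y_1,\ldots,y_n]$ such that $R$ is the image of $Z(P)$ under the first projection.
\end{thm}

\begin{thm}[Sun \cite{Su21}]\label{sun}
No algorithm decides whether a given $P\in\bbZ[y_1,\ldots,y_{11}]$ has a zero in $\bbZ^{11}$.
\end{thm}

Theorem \ref{sun} is needed only for the explicit bounds on the dimension. Theorem \ref{thmB} is contained in the next statement.

\begin{thm}\label{undecidable}
Let $d\geqslant14$. Let $\mathcal P$ be a class of smooth quasi-projective varieties of dimension $d$ over $\bbQ$. Assume that $\mathcal P$ contains all those which are Stein, and that no member of $\mathcal P$ contains a complete curve. Then $\mathcal P$ is not recursively enumerable. In particular, membership in $\mathcal P$ is undecidable.
\end{thm}

\begin{proof}
Let $P\in\bbZ[y_1,\ldots,y_{11}]$. By Theorem \ref{thmA}, the variety $X_P\times\bbA^{d-14}$ is Stein if $Z(P)=\varnothing$, and it contains a complete curve otherwise. So it belongs to $\mathcal P$ if and only if $Z(P)=\varnothing$.

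If $\mathcal P$ were recursively enumerable, the set of $P$ with $Z(P)=\varnothing$ would be recursively enumerable. Its complement is recursively enumerable, so this set would be decidable. This contradicts Theorem \ref{sun}.
\end{proof}

\begin{rmk}
Theorem \ref{undecidable} also applies to holomorphic separability, and to the existence of a strictly plurisubharmonic function. It has the usual logical consequence. If ZFC is consistent, then some $X_P$ of dimension $14$ is Stein although ZFC does not prove it. Indeed, a proof that $X_P$ is Stein yields a proof that $Z(P)=\varnothing$, and this is then true by consistency. The polynomials admitting such a proof form a recursively enumerable set, so they are not all the polynomials without integral zero.
\end{rmk}

\begin{prop}\label{resets}
Let $R\subset\bbZ$ be recursively enumerable. There is a smooth morphism from a quasi-projective variety over $\bbQ$ to $\bbA^1$ whose fiber at $a\in\bbC$ is Stein if and only if $a\notin R$.
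\end{prop}

\begin{proof}
Take $P$ as in Theorem \ref{dprm}, and consider the morphism $y_1:X_P\to\bbA^1$. Apply Theorem \ref{main} to the hyperplanes $Y'=\{y_1=a\}$.
\end{proof}

\begin{prop}\label{convexity}
Let $d\geqslant15$. No algorithm decides whether a smooth quasi-projective variety of dimension $d$ is holomorphically convex.
\end{prop}

\begin{proof}
Let $L\to C$ be the total space of the line bundle $\calO_C(c)$. The Taylor coefficients along the zero section of a holomorphic function on $L$ are sections of the bundles $\calO_C(-kc)$ for $k\geqslant0$. So this function is constant. As $L^{\an}$ is not compact, it is not holomorphically convex.

For $P\in\bbZ[y_1,\ldots,y_{11}]$, consider $(X_P\times_CL)\times\bbA^{d-15}$. If $Z(P)=\varnothing$, it is a vector bundle over a Stein manifold, so it is Stein. If $y\in Z(P)$, it contains $C_y\times_CL\cong L$ as a closed subvariety, so it is not holomorphically convex. We conclude by Theorem \ref{sun}.
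\end{proof}

\section{Quasi-affine and rational varieties}\label{secspecial}

\subsection{Open subsets of affine varieties}\label{secquasiaffine}

A quasi-affine variety has no complete curve, but the Question remains undecidable in this class. Choose an immersion $X_P\subset\bbP^N\times\bbA^n$ over $\bbA^n$. Let $W_P$ be the preimage of $X_P$ in $(\bbA^{N+1}\setminus\{0\})\times\bbA^n$, and let $V_P$ be the closure of $W_P$ in $\bbA^{N+1}\times\bbA^n$. Then $W_P$ is a $\bbG_m$-torsor over $X_P$. It is a smooth open subset of the affine variety $V_P$, of dimension $n+4$.

\begin{prop}\label{quasiaffine}
The variety $W_P$ is Stein if and only if $Z(P)=\varnothing$. Moreover, the set of points of $V_P^{\an}$ at which $W_P^{\an}$ is not locally Stein has image $Z(P)$ in $\bbC^n$.
\end{prop}

\begin{proof}
Let $Y'\subset\bbC^n$ be a Stein open set disjoint from $Z(P)$. By Theorem \ref{main} and \S\ref{conventions}(3), its preimage in $W_P^{\an}$ is Stein. If $Z(P)=\varnothing$, we can take $Y'=\bbC^n$. In general $Z(P)$ is closed, so we can take for $Y'$ a small ball around any $y\notin Z(P)$. Thus $W_P^{\an}$ is locally Stein at all points above such a $y$.

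Now let $y\in Z(P)$. Let $K\subset V_P^{\an}$ be the affine cone over $C_y$. It is an irreducible surface which meets $V_P\setminus W_P$ only at its vertex $o$. Let $\Omega$ be any open neighborhood of $o$ in $V_P^{\an}$. Then $(K\cap\Omega)\setminus\{o\}$ is a closed analytic subset of $W_P^{\an}\cap\Omega$. By Riemann's second extension theorem, applied on the normalization of $K$, every holomorphic function on this subset is bounded near $o$. A sequence in it which tends to $o$ has no accumulation point in $W_P^{\an}\cap\Omega$. Hence $W_P^{\an}\cap\Omega$ is not Stein. The case $\Omega=V_P^{\an}$ shows that $W_P$ is not Stein.
\end{proof}

\begin{cor}\label{quasiaffinecor}
Assertions (3) and (4) of Proposition \ref{propC} hold.
\end{cor}

\begin{proof}
For the undecidability statements, take $n=11$, apply Proposition \ref{quasiaffine} and Theorem \ref{sun}, and multiply by an affine space to raise the dimension. For $n=1$ and $P=0$, the set of points at which $W_P^{\an}$ is not locally Stein has image $\bbZ$ in $\bbC$. So it is not constructible, by Chevalley's theorem.
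\end{proof}

\subsection{Rational varieties}

The varieties $X_P$ dominate a curve of positive genus. We remove this feature by taking a finite quotient.

\begin{prop}\label{rational}
Let $d\geqslant50$. No algorithm decides whether a smooth quasi-projective variety of dimension $d$, rational over $\bbQ$, is Stein.
\end{prop}

\begin{proof}
We use the admissible curve of Example \ref{extwo}, with $m=n=12$. Choose $C_1\subset E$ stable under $x\mapsto-x$. For $j=0,1$, choose a section $s_j:C_j\to G$ of $G\to E$. The map $b_j(x)=s_j(x)+s_j(-x)$ takes its values in $\bbG_a$. Replacing $s_j$ by $s_j-\frac12b_j$, we may assume that $s_j$ is odd. Then $s_1(0)=0$, and $\phi=s_1-s_0$ is odd. Write $s_1|_D=z\tau$ with $\tau\in\Lie(G)$. We take for $s_{i,j}$ the map $s_j$ followed by the inclusion of the $i$-th factor of $G^n$.

Let $F\in\bbZ[y_2,\ldots,y_{12}]$, and fix a non-zero vector $v\in\Lie(G)$. Put
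\[ Q(y)=\prod_{\text{signs}}F(\pm y_2,\ldots,\pm y_{12}),\qquad P(y)=\big(y_iQ(y)\,v\big)_{1\leqslant i\leqslant n}\in\frakg\otimes\bbQ[y]. \]
Let $X\subset X_P$ be the open subset where $y_1\neq0$, with $X_P$ as in Definition \ref{defXP}. It has dimension $37$. The polynomial $P$ has an integral zero with $y_1\neq0$ if and only if $F$ has an integral zero. By Theorem \ref{main}, $X$ is Stein if and only if $F$ has no integral zero.

Let the group $\Gamma=\{\pm1\}^{n+1}$ act on both charts of $T$ by
\[ (\epsilon_0,\ldots,\epsilon_n)\cdot\big((g^{(i)})_i,\,x,\,(y_i)_i\big)=\big((\epsilon_ig^{(i)})_i,\,\epsilon_0x,\,(\epsilon_0\epsilon_iy_i)_i\big). \]
The gluing rule is $g_1^{(i)}=g_0^{(i)}+y_i\phi(x)$, and it is preserved because $\phi$ is odd. The section $e_P$ is given by $g_1^{(i)}=z\,y_i(\tau+Q(y)v)$. It is preserved because $Q$ is even in each variable and $x\mapsto-x$ acts on $D$ by $z\mapsto-z$. So $\Gamma$ acts on $X_P$ and on $X$.

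It also acts freely on $\bbG_m^{n+1}$ by multiplication. Therefore
\[ X'=(X\times\bbG_m^{n+1})/\Gamma \]
is a smooth quasi-projective variety of dimension $50$, computable from $F$. The Stein property is invariant under finite unramified coverings, in both directions. So $X'$ is Stein if and only if $F$ has no integral zero.

We finally show that $X'$ is rational. The odd section $s_0$ identifies $G$ birationally with $E\times\bbA^1$, in such a way that inversion acts by $-1$ on both factors. So the function field of $X\times\bbG_m^{n+1}$ is a purely transcendental extension of $k=\bbQ(E^{n+1})$, generated by eigenvectors of $\Gamma$.

The group $\Gamma$ acts faithfully on $k$, so every character of $\Gamma$ occurs in $k$. Multiplying the generators by suitable elements of $k$, we make them invariant. Hence $\bbQ(X')$ is purely transcendental over $k^\Gamma$. The latter is the function field of $(E/{\pm1})^{n+1}=(\bbP^1)^{n+1}$. We conclude by applying Theorem \ref{sun} to the varieties $X'\times\bbA^{d-50}$.
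\end{proof}

\end{document}
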